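# The Komlós–Major–Tusnády rate for hyperbolic dynamics and inhomogeneous Markov chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that sums of random vectors governed by an analytic family of operators with a spectral gap stay almost surely within $O(\log n)$ of a Brownian motion. This rate is optimal. It proves the conjecture of Cuny, Dedecker, Korepanov and Merlevède for nonuniformly expanding maps with exponential tails. It also covers Axiom A flows, the finite-horizon Lorentz gas and random matrix products. For inhomogeneous Markov chains and sequential expanding maps we obtain the error $O(\log \operatorname{Var}S_n)$, however slowly the variance diverges.

## 1. Introduction

Say that an $\mathbb R^d$-valued process $S_t$, in discrete or continuous time, has the **KMT property** if it can be coupled with a centred, possibly degenerate, Brownian motion $W$ so that, for some $\mu\in\mathbb R^d$,
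$$S_t=t\mu+W(t)+O(\log t)\quad\text{a.s.}$$

### Previous results

For i.i.d. summands with an exponential moment, the KMT property is due to Komlós, Major and Tusnády [KMT] when $d=1$, and to Zaitsev [Z] in general. It is also known for processes that regenerate: bounded functionals of geometrically ergodic Markov chains (Merlevède and Rio [MR]) and cumulative processes (Bashtova and Shashkin [BS]). Without regeneration, the best rates I know of are the following.

* **Hölder observables of chaotic maps, $d=1$.** The rate $o(n^\varepsilon)$ of [BLW, Ko] was improved to $O(\log^2n)$ by Cuny, Dedecker, Korepanov and Merlevède [CDKM]. In the remark following their main theorem they conjecture $O(\log n)$, for the doubling map and for all nonuniformly expanding maps with exponential return-time tails.
* **Vector observables and flows.** Gouëzel's spectral theorem [Go] gives $o(n^{1/4+\varepsilon})$. Polynomial rates for hyperbolic flows and the Lorentz gas are in [MN1, MN2].
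* **Random matrix products.** The rate is $O(\log^3n)$ under an exponential moment and $O(\log^2n)$ for compact support [CDM]. The recent extension [RMP] also has $O(\log^3n)$.
* **Inhomogeneous chains and sequential maps.** With no assumption on the growth of $V_n=\operatorname{Var}S_n$, the rate is $o(V_n^{1/4+\varepsilon})$ [H, DH].

### New results

**Theorem 1.** *The following processes have the KMT property. Observables are Hölder and $\mathbb R^d$-valued.*

(a) *Birkhoff sums for a nonuniformly expanding map with exponential return-time tails, under its physical measure. In particular, the conjecture of [CDKM] is true.*

(b) *Birkhoff sums for a map modelled by a hyperbolic Young tower with exponential tails [Y], and the position of the particle in the planar periodic Lorentz gas with finite horizon.*

(c) *Birkhoff sums on a mixing basic set of an Axiom A diffeomorphism, and Birkhoff integrals on a basic set of an Axiom A flow, under the equilibrium state of a Hölder potential.*

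(d) *$\log\|A_n\cdots A_1x\|$, where $x\neq0$ and the $A_k$ are i.i.d. invertible matrices with a strongly irreducible, proximal law such that $\mathbb E\max(\|A_1\|,\|A_1^{-1}\|)^\varepsilon<\infty$ for some $\varepsilon>0$.*

Theorem 1 follows from an abstract result. Write $S_{a,b}=X_{a+1}+\dots+X_b$, $S_n=S_{0,n}$ and $V_n=\operatorname{Cov}S_n$. The dot product on $\mathbb C^d$ is bilinear, and $z^2=z\cdot z$.

**Condition (S).** The vectors $X_1,\dots,X_n\in\mathbb R^d$ are adapted to a filtration $(\mathcal F_k)_{0\le k\le n}$. There are complex Banach spaces $\mathcal B_k$, vectors $e_k\in\mathcal B_k$, linear maps $J_k:\mathcal B_k\to L^1(\mathcal F_k)$, and operators $Q_k(z):\mathcal B_k\to\mathcal B_{k-1}$ holomorphic in $\{z\in\mathbb C^d:|z|<r\}$. With $Q_{a,b}=Q_{a+1}\cdots Q_b$ and constants $A\geq1$, $0<\theta<1$, they satisfy:

* (S1) $\|e_k\|,\|J_k\|,\|Q_k(z)\|\le A$, $\ J_ke_k=1$ and $Q_k(0)e_k=e_{k-1}$.
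* (S2) $\mathbb E[e^{z\cdot X_k}J_kg\mid\mathcal F_{k-1}]=J_{k-1}Q_k(z)g$ for $g\in\mathcal B_k$.
* (S3) $\|Q_{a,b}(0)g\|\le A\theta^{b-a}\|g\|$ whenever $\mathbb EJ_bg=0$.

An infinite sequence satisfies (S) if one of the following holds with constants independent of $n$.

* *Forward case:* every $(X_1,\dots,X_n)$ satisfies (S).
* *Backward case:* every $(X_n,\dots,X_1)$ satisfies (S), with $(X_k)_{k>n}$ being $\mathcal F_0$-measurable.

The sequence is *homogeneous* if $(\mathcal B_k,e_k,Q_k)=(\mathcal B,e,Q)$ is fixed and $Q(0)^k$ converges in norm, exponentially fast, to a projection $g\mapsto\pi(g)e$. Then (S3) is automatic, because $\mathbb EJ_bg=\mathbb EJ_0Q(0)^bg=\pi(g)+O(\theta^b\|g\|)$.

**Theorem 2.** *The partial sums of a homogeneous sequence satisfying (S) have the KMT property.*

**Theorem 3.** *Let $(X_k)_{k\geq1}$ satisfy (S).*

(i) *Suppose that, for some $\kappa\in(0,1]$ and all $a\le b$,*
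$$\operatorname{Cov}S_{a,b}\ge(\kappa(b-a)-A)I.\tag{N}$$
*Then there is a coupling with a centred Gaussian process $G$ with independent increments such that $\operatorname{Cov}G(n)=V_n+O(\log n)$ and $S_n-\mathbb ES_n=G(n)+O(\log n)$ a.s.*

(ii) *Suppose instead that $d=1$, $|X_k|\le A$, $\|J_kg\|_\infty\le A\|g\|$ and $V_n\to\infty$. Then there is a coupling with a standard Brownian motion $B$ such that*
$$S_n-\mathbb ES_n=B(V_n)+O(\log V_n)\quad\text{a.s.}$$

Section 8 applies (ii) to uniformly contracting inhomogeneous Markov chains and to the sequential maps of [DH]. It also shows that $O(\log n)$ is optimal for every bounded observable with nonzero limiting variance.

### Method and credit

One step draws on the law of the iterated logarithm of Chen, Chen and Hong [CCH] for decreasing-step schemes. They pass to a grid that is quasi-uniform in an intrinsic clock. Along it they write the sum as a predominant martingale plus a remainder that does not accumulate. We use their grid and martingale in Section 7, with the variance as the clock. Variance blocks also appear in [H, DH], and the martingale goes back to Gordin.

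Martingale embedding cannot beat $n^{1/4}$, so we approximate $S_n$ by a sum of *independent* vectors with smooth densities (Section 4). This is the main new step. We add noise to the partial sums rather than to the increments, and then move a single Gaussian vector backwards through the sequence. It converts one block at each move.

As in [Go], only small frequencies are used. Section 2 is a sequential perturbation argument of the kind found in [DH]. Section 5 is a dyadic construction in the tradition of [KMT, Z, GZ].

**Conventions.** The constants $C,c>0$ depend only on the dimension and the constants in the hypotheses. We freely use maximal couplings and the gluing of couplings on Polish spaces. We also use the standard almost sure bound
$$|W(s')-W(s)|=O\Big(\sqrt{(1+s'-s)\log(2+s')}\Big)\quad\text{uniformly in }0\le s\le s'.\tag{1}$$

Under (S), Cauchy's estimate gives $|\mathbb EX_k|\le C$. Multiplying $Q_k(z)$ by $e^{-z\cdot\mathbb EX_k}$, we may assume $\mathbb EX_k=0$. We do so in Sections 2–7, except in the proof of Theorem 2.

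## 2. Perturbation

**Lemma 4.** *Let $X_1,\dots,X_n$ satisfy (S). There are $r_1\ge c$ and holomorphic functions $p_k(z),\omega_{a,b}(z,w)\in\mathbb C$ and $h_{a,b}(z)\in\mathcal B_a$, bounded by $C$ for $|z|,|w|<r_1$, with the following properties. The functions $p_k$ and $\omega_{a,b}$ are real at real points, and $p_k(0)=\omega_{a,b}(z,z)=\omega_{0,b}(z,w)=0$. With $\Lambda_{a,b}=\sum_{a<k\le b}p_k$:*

(a) $\mathbb E[e^{z\cdot S_{a,b}}\mid\mathcal F_a]=e^{\Lambda_{a,b}(z)}J_ah_{a,b}(z)$ *and* $\mathbb Ee^{z\cdot S_{a,b}}=e^{\Lambda_{a,b}(z)+\omega_{a,b}(0,z)}$.

(b) $\|Q_{a,b}(z)\|\le C(1+|e^{\Lambda_{a,b}(z)}|)$.

(c) *For $a\le b\le b'$ and real $u,v$ with $|u|,|v|<r_1$,*
$$\Big\|\mathbb E[e^{iu\cdot S_{a,b}+iv\cdot S_{b,b'}}\mid\mathcal F_a]-e^{\Lambda_{b,b'}(iv)+\omega_{b,b'}(iu,iv)}\,\mathbb E[e^{iu\cdot S_{a,b}}\mid\mathcal F_a]\Big\|_1\le Ce^{-c(b-a)}.$$

*Proof.* Put $\nu_k=\mathbb EJ_k$, so that $\nu_{k-1}Q_k(0)=\nu_k$. Decompose $x\in\mathcal B_k$ as $te_k+x^\circ$ with $\nu_k(x^\circ)=0$, and set
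$$|x|=|t|+\max_{0\le a\le k}\theta^{a-k}\|Q_{a,k}(0)x^\circ\|.$$
By (S3) this norm is uniformly equivalent to the original one. In it, $Q_k(0)$ contracts $\ker\nu_k$ by the factor $\theta$. Let $\varepsilon=(1-\theta)/4$. By Cauchy's estimate, $|Q_k(z)-Q_k(0)|\le\varepsilon$ for $|z|<r_1$, with $r_1\ge c$.

Define recursively
$$\nu_0^z=\nu_0,\qquad\lambda_k(z)=\nu_{k-1}^zQ_k(z)e_k,\qquad\nu_k^z=\lambda_k(z)^{-1}\nu_{k-1}^zQ_k(z).$$
Then $\nu_k^z(e_k)=1$. If $|\nu_{k-1}^z|\le1$, then $|\lambda_k-1|\le\varepsilon$, and $\nu_k^z$ has norm at most $(\theta+\varepsilon)/(1-\varepsilon)\le1$ on $\ker\nu_k$. So $|\nu_k^z|\le1$ for all $k$. Let $p_k$ be the principal logarithm of $\lambda_k$.

Since $|t|\le|\nu_k^z(x)|+|x^\circ|$, we have
$$|(Q_k(z)x)^\circ|\le\theta|x^\circ|+\varepsilon|x|\le(1-2\varepsilon)|x^\circ|+\varepsilon|\nu_k^z(x)|.\tag{2}$$
Put $h_{a,b}(z)=e^{-\Lambda_{a,b}(z)}Q_{a,b}(z)e_b$, so that $\nu_a^z(h_{a,b}(z))=1$. Downward induction on $a$, using (2), gives $|h_{a,b}^\circ|\le1$ and hence $|h_{a,b}|\le3$.

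The operator $Q_k(z)$ maps $\ker\nu_k^z$ into $\ker\nu_{k-1}^z$. Iterating (2) from $x-\nu_b^z(x)e_b$ therefore gives
$$|Q_{a,b}(z)x-\nu_b^z(x)Q_{a,b}(z)e_b|\le2(1-2\varepsilon)^{b-a}|x|.\tag{3}$$

Next, $\nu_a^z(h_{a,b}(w))=1+(\nu_a^z-\nu_a^w)(h_{a,b}(w))$. After decreasing $r_1$, this is within $1/2$ of $1$ by Cauchy's estimate. Let $\omega_{a,b}(z,w)$ be its principal logarithm.

Iterating (S2) yields
$$\mathbb E[e^{z\cdot S_{a,b}+w\cdot S_{b,b'}}\mid\mathcal F_a]=J_aQ_{a,b}(z)Q_{b,b'}(w)e_{b'}.$$
For real $z,w$ the iteration involves only nonnegative variables, and the result supplies the integrability needed for complex $z,w$. This identity gives (a), and its case $a=0$ gives the reality statements. Part (b) follows from (3).

For (c), apply (3) with $z=iu$ and $x=e^{\Lambda_{b,b'}(iv)}h_{b,b'}(iv)$. This vector is bounded by (a), since characteristic functions have modulus at most one. ∎

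Differentiating (a) at $0$ gives
$$\nabla p_k(0)=0,\qquad\nabla^2\Lambda_{a,b}(0)=V_b-V_a=\operatorname{Cov}S_{a,b}+O(1),\qquad\|V_k-V_{k-1}\|\le C.\tag{4}$$
In particular, covariances of adjacent sums add up to within $O(1)$. That statement is invariant under time reversal. Chernoff's bound and (a) also give
$$\mathbb P(|S_{a,b}|>Cm)\le Ce^{-m}\qquad(b-a\le m).\tag{5}$$

## 3. Three finite-dimensional lemmas

Fix a smooth radial function $0\le\chi\le1$, equal to $1$ on $|t|\le1$ and to $0$ on $|t|\ge2$.

**Lemma 5.** *For each $q$ there are $\varepsilon_0,R_0,C>0$ with the following property. Let $R\ge R_0$ and $0<\delta\le\varepsilon_0/R$. Let $\Phi(z)=z^2/2+\Psi(z)$ be holomorphic for $z\in\mathbb C^q$, $|z|<4R$, real at real points, and such that $|\Psi(z)|\le\delta|z|^3$. Put*
$$F(x)=(2\pi)^{-q}\int\chi(t/R)e^{\Phi(it)-it\cdot x}\,dt.$$
*Then $F$ is real, $\int F=1$, and for $|x|\le R/4$ and $0\le\rho\le R/4$,*
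$$C^{-1}e^{-|x|^2}\le F(x)\le Ce^{-|x|^2/4},\qquad\int_{|y|>\rho}|F(y)|\,dy\le Ce^{-\rho^2/8},$$
$$|\nabla F(x)+xF(x)|\le C\delta(1+|x|^2)F(x)+Ce^{-R^2/4}.$$

*Proof.* The first two claims follow from conjugation symmetry and Fourier inversion. Cauchy's estimates give $|\nabla^j\Psi(z)|\le C\delta|z|^{3-j}$ for $|z|\le3R$ and $j\le3$. Take $\varepsilon_0$ so small that $3C\delta R\le1/100$. Then, in this ball,
$$\operatorname{Re}\Phi(h+it)\le0.51|h|^2-0.49|t|^2.\tag{6}$$

*Shifting the contour.* For holomorphic $H$ and real $h$, integration by parts gives
$$\frac d{d\sigma}\int\chi(t/R)H(\sigma h+it)\,dt=\frac iR\int h\cdot(\nabla\chi)(t/R)\,H(\sigma h+it)\,dt.$$
Take $H(z)=e^{\Phi(z)-z\cdot x}$, $|h|\le R/2$ and $h\cdot x\ge0$. By (6), $|H|\le e^{-R^2/3}$ wherever the right-hand integrand is nonzero. So replacing $it$ by $h+it$ in the definition of $F$ changes it by $O(e^{-R^2/4})$. For $|x|\le R/4$ the same holds for $\nabla F+xF$, whose integrand is $(x-z)H(z)$.

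*Local estimates.* Let $|x|\le R/4$. The contraction principle on $|h|\le2|x|$ gives a solution of $h=x-\nabla\Psi(h)$, with $|h-x|\le\min(|x|/50,C\delta|x|^2)$. Then
$$E:=\Phi(h)-h\cdot x=-\tfrac12|x|^2+\tfrac12|h-x|^2+\Psi(h)\in[-|x|^2,-|x|^2/4].$$
For $|t|\le2R$, Taylor's formula gives
$$H(h+it)=\exp\big(E-\tfrac12t\cdot\nabla^2\Phi(h)t+\eta(t)\big),$$
where $\|\nabla^2\Phi(h)-I\|\le1/100$ and $|\eta(t)|\le\min(C\delta|t|^3,|t|^2/100)$.

Deleting $\eta$ changes the integrals of $\chi H$ and $t\chi H$ by $O(\delta e^E)$. After the deletion, the first integral is comparable to $e^E$ and the second vanishes by symmetry. Since $e^E\ge e^{-R^2/16}$ dominates the contour error and $x-z=(x-h)-it$, the pointwise estimates follow.

*Tail.* For $|x|>\rho$ take $h=\rho x/|x|$. Then (6) gives $|F(x)|\le Ce^{-\rho^2/4}$. By (6) and Cauchy's estimates on unit balls, the derivatives of $\chi(t/R)e^{\Phi(it)}$ up to order $2q+2$ have $L^1$ norm at most $C$. Hence also $|F(x)|\le C(1+|x|)^{-2q-2}$. Integrate the geometric mean of these two bounds. ∎

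Call $L$ **$m$-regular** (with constant $A'$) if it is holomorphic on $\{z\in\mathbb C^q:|z|<1/A'\}$, real at real points, and
$$L(0)=0,\qquad|L|\le A'm,\qquad\nabla^2L(0)\ge(m/A')I.$$
Near $0$, such an $L$ equals its second-order Taylor polynomial plus $O(m|z|^3)$. So there is $r_0\in(0,1/A')$, independent of $m$, such that $\operatorname{Re}L(it)\le-cm|t|^2$ for $|t|\le r_0$.

The next lemma says that every $m$-regular function is, up to an exponentially small error, a cumulant generating function.

**Lemma 6.** *If $L$ is $m$-regular and $m\ge C$, there is a random vector $Z$ with $\mathbb P(|Z|>Cm)\le Ce^{-cm}$ and*
$$\big|\mathbb Ee^{it\cdot Z}-e^{L(it)}\mathbf 1_{|t|\le r_0}\big|\le Ce^{-cm(1+|t|^2)}\qquad(t\in\mathbb R^q).\tag{7}$$

We say that such a $Z$ **realizes** $L$. Decreasing $r_0$ preserves (7), with new constants.

*Proof.* Put $L'(z)=L(z)-mz^2/(4A')$, $b=\nabla L(0)$ and $\Sigma=\nabla^2L'(0)$. Then $|b|\le Cm$ and $cmI\le\Sigma\le CmI$. Lemma 5 applies to
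$$\Phi(z)=L'(\Sigma^{-1/2}z)-b\cdot\Sigma^{-1/2}z$$
with $\delta=C/\sqrt m$ and $R=c\sqrt m$. We take $R$ small enough that also $4R\|\Sigma^{-1/2}\|\le r_0$.

Let $Z_0$ have density proportional to $F\mathbf 1_{|x|\le R/4}$, which is nonnegative. By the tail bound in Lemma 5, its characteristic function is uniformly within $Ce^{-cm}$ of $\chi(t/R)e^{\Phi(it)}$.

Let $Z$ be $b+\Sigma^{1/2}Z_0$ plus an independent $N(0,\frac m{2A'}I)$ vector. Then
$$\mathbb Ee^{it\cdot Z}=\chi(\Sigma^{1/2}t/R)e^{L(it)}+O(e^{-cm(1+|t|^2)}).$$
This cutoff differs from $\mathbf 1_{|t|\le r_0}$ only for $c\le|t|\le r_0$, where $|e^{L(it)}|\le e^{-cm}$. This proves (7), and the tail bound for $Z$ is immediate. ∎

Let $\mathcal N$ be the standard Gaussian law on $\mathbb R^d$. The next proof uses the heat-flow map of Kim and Milman [KM].

**Lemma 7.** *Let $P$ be smooth and compactly supported, let $a\ge1$, and suppose*
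$$|\nabla P(x)|\le\min\big(\tfrac12(a+|x|),\ \delta(a^2+|x|^2)\big).$$
*Then there is a map $T$ sending the probability measure proportional to $e^P\mathcal N$ to $\mathcal N$, such that*
$$|T(x)-x|\le C\delta(a^2+|x|^2),\qquad|x|\le C(a+|T(x)|).$$

*Proof.* Let $u_t(x)=\int e^{P(e^{-t}x+\sqrt{1-e^{-2t}}\,y)}\mathcal N(dy)$. It satisfies $\partial_tu=\Delta u-x\cdot\nabla u$. Hence $u_t\mathcal N$ solves the continuity equation with velocity $v_t=-\nabla\log u_t$. Both $v_t$ and $\nabla v_t$ are bounded by a $P$-dependent multiple of $e^{-t}$. So the flow $\dot x_t=v_t(x_t)$ converges to a map $T$ with the required push-forward.

We have $v_t(x)=-e^{-t}\mathbb E\nabla P(Y)$, where $Y$ has density proportional to $e^{P(y)-|y-y_0|^2/(2\sigma^2)}$, with $y_0=e^{-t}x$ and $\sigma^2=1-e^{-2t}$. Integration by parts gives
$$\mathbb E|Y-y_0|^2=\sigma^2\big(d+\mathbb E(Y-y_0)\cdot\nabla P(Y)\big)\le d+\tfrac12\mathbb E\big[|Y-y_0|(a+|x|+|Y-y_0|)\big].$$
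Therefore $\mathbb E|Y|^2\le C(a^2+|x|^2)$, and
$$|v_t(x)|\le Ce^{-t}\min\big(a+|x|,\ \delta(a^2+|x|^2)\big).$$
The first bound and Gronwall's inequality show that $a+|x_t|$ stays comparable to $a+|x_0|$. Integrating the second bound finishes the proof. ∎

## 4. Reduction to independent smooth blocks

In Sections 4 and 5, the vectors $X_1,\dots,X_n$ satisfy (S) and (N), with $n\ge2$. Fix an integer $m$ with $K\log n\le m\le n$. The large constant $K$ is chosen last. Thus $m$ is as large as needed, and a factor $n^C$ can be absorbed into $e^{-cm}$ by halving $c$. Put
$$N=\lfloor n/m\rfloor,\qquad Y_j=S_{(j-1)m,jm},\qquad\Lambda_j=\Lambda_{(j-1)m,jm},\qquad\Sigma_j=V_{jm}-V_{(j-1)m}.$$
By (4) and (N), each $\Lambda_j$ is $m$-regular, with gradient $0$ and Hessian $\Sigma_j$ at the origin. Let $\Theta$ be any $\mathcal F_0$-measurable random element of a Polish space.

**Proposition 8.** *There is a coupling of $(\Theta,X)$ with independent vectors $Z_1,\dots,Z_N$, jointly independent of $\Theta$, such that $Z_j$ realizes $\Lambda_j$ and*
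$$\mathbb P\Big(\max_{i\le N}|S_{im}-(Z_1+\dots+Z_i)|>Cm\Big)\le Ce^{-cm}.$$

*Proof.* Let $\gamma=\kappa/6$. For $2\le j\le N$ define
$$L_j(z,w)=\Lambda_j(w)+\omega_{(j-1)m,jm}(z,w)+\tfrac m2\big[(z-w)^2+\gamma w^2-\gamma z^2\big].$$
On real vectors, its Hessian form at $0$ is at least
$$m\big(\kappa|w|^2+|z-w|^2-\gamma|z|^2\big)-C(|z|^2+|w|^2)\ge(\kappa m/6-C)(|z|^2+|w|^2).$$
So $L_j$ is $m$-regular on $\mathbb C^{2d}$. Let $(U_j,U_j')$ realize it, with $r_0<r_1$. Since $L_j(z,z)=\Lambda_j(z)$, the vector $Z_j=U_j+U_j'$ realizes $\Lambda_j$.

Let $Z_1$ realize $\Lambda_1$, and let $\xi_j\sim N(0,mI)$ and $\Gamma_j\sim N(0,\gamma mI)$. Take $Z_1$, the pairs $(U_j,U_j')$, the $\xi_j$ and the $\Gamma_j$ independent of each other and of $\mathcal F_n$. Put $U_{N+1}=0$.

**Step 1: one move.** Let $\Theta_j=(\Theta,X_1,\dots,X_{(j-2)m})$. We claim that the laws of
$$(\Theta_j,\ Y_{j-1}+\xi_{j-1},\ Y_j-\xi_{j-1}+\Gamma_j)\quad\text{and}\quad(\Theta_j,\ Y_{j-1}+\Gamma_{j-1}+U_j,\ U_j')\tag{8}$$
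are within $Ce^{-cm}$ in total variation.

Let $\varphi(u,v)$ be the conditional characteristic function of $(Y_{j-1},Y_j)$ given $\Theta_j$. The conditional characteristic functions of the two pairs in (8) differ by
$$D(u,v)=\varphi(u,v)e^{-\frac m2(|u-v|^2+\gamma|v|^2)}-\varphi(u,0)e^{-\frac m2\gamma|u|^2}\,\mathbb Ee^{iu\cdot U_j+iv\cdot U_j'}.$$
For $|(u,v)|>r_0$, both terms are $O(e^{-cm(1+|u|^2+|v|^2)})$. For $|(u,v)|\le r_0$, (7) and the definition of $L_j$ give
$$|D(u,v)|\le\big|\varphi(u,v)-\varphi(u,0)e^{\Lambda_j(iv)+\omega_{(j-1)m,jm}(iu,iv)}\big|+Ce^{-cm}.$$
This has expectation at most $Ce^{-cm}$ by Lemma 4(c), since $\Theta_j$ is $\mathcal F_{(j-2)m}$-measurable. Hence $\mathbb E\int|D|\le Ce^{-cm}$.

By Fourier inversion, the expected supremum distance between the two conditional densities is at most $Ce^{-cm}$. The ball of radius $Cm$ has volume $O(m^{2d})$. By (5) and Lemma 6, each pair lies outside this ball with probability at most $Ce^{-cm}$. The claim follows.

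**Step 2: iteration.** For $1\le j\le N$ define a path $H_j$ on $\{1,\dots,N\}$ by
$$H_j(i)=\begin{cases}S_{im}+\xi_i,&i<j,\\ S_{jm}+\Gamma_j+Z_{j+1}+\dots+Z_i+U_{i+1},&i\ge j.\end{cases}$$
Fix $j\ge2$. From a triple $(\Theta_j,\alpha,\beta)$, build the path whose value at $i$ is

* $S_{im}+\xi_i$ for $i\le j-2$;
* $S_{(j-2)m}+\alpha$ for $i=j-1$;
* $S_{(j-2)m}+\alpha+\beta+Z_{j+1}+\dots+Z_i+U_{i+1}$ for $i\ge j$.

The first triple in (8) produces $H_j$, and the second produces $H_{j-1}$. The other inputs, $(\xi_i)_{i\le j-2}$ and $(U_l,U_l')_{l>j}$, are independent of both triples. Summing Step 1 over $j$, the laws of $(\Theta,H_N)$ and $(\Theta,H_1)$ are within $CNe^{-cm}$ in total variation.

Now couple two copies of the whole construction so that they share $\Theta$, using a maximal coupling of these paths conditionally on $\Theta$. Outside probability $CNe^{-cm}$, the path $H_N$ of the first copy equals the path $H_1$ of the second.

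In the first copy, $H_N(i)-S_{im}$ is $\xi_i$ or $\Gamma_N$. In the second,
$$H_1(i)-(Z_1+\dots+Z_i)=Y_1+\Gamma_1-Z_1+U_{i+1}.$$
Outside probability $CNe^{-cm}$, all these vectors have norm at most $Cm$. Take $X$ from the first copy and the $Z_j$ from the second. ∎

## 5. The dyadic coupling

**Proposition 9.** *There is a coupling of $(\Theta,X)$ with independent vectors $G_j\sim N(0,\Sigma_j)$, $j\le N$, jointly independent of $\Theta$, such that*
$$\mathbb P\Big(\max_{k\le n}\Big|S_k-\sum_{j\le k/m}G_j\Big|>Cm\Big)\le Ce^{-cm}.$$

*Proof.* By Proposition 8 and (5), it suffices to approximate the partial sums of the $Z_j$, using only the $Z_j$ and independent randomness. Append independent $N(0,mI)$ vectors, with $\Lambda_j(z)=mz^2/2$, so that the number of vectors is $2^M\le2n$.

For a dyadic interval $I\subset I_*=\{1,\dots,2^M\}$ put
$$\Sigma_I=\sum_{j\in I}\Sigma_j,\qquad y_I=\Sigma_I^{-1/2}\sum_{j\in I}Z_j,\qquad\delta_I=(m|I|)^{-1/2}.$$
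The eigenvalues of $\Sigma_I$ are comparable to $m|I|$.

**Step 1: densities.** Lemma 5 applies to $\Phi_I(z)=\sum_{j\in I}\Lambda_j(\Sigma_I^{-1/2}z)$, with $\delta=C\delta_I$ and a common radius $R=c\sqrt m$ satisfying $4R\|\Sigma_I^{-1/2}\|\le r_0$. Call the resulting function $F_I$.

Multiply the estimates (7) over $j\in I$, noting that all factors have modulus at most one. This gives
$$\big|\mathbb Ee^{it\cdot y_I}-\chi(t/R)e^{\Phi_I(it)}\big|\le C|I|e^{-cm-c|t|^2/|I|}+e^{-c|t|^2}\mathbf 1_{|t|\ge R}.$$
So $y_I$ has a smooth density $f_I$, and $\|f_I-F_I\|_{C^1}\le Ce^{-cm}$.

Let $\rho=c_1\sqrt m$. If $c_1$ is small, then on $|y|\le3\rho$ all the additive errors are exponentially smaller than $F_I(y)\ge C^{-1}e^{-|y|^2}$. Since also $e^{-cm}\le C\delta_I$, Lemma 5 gives
$$0<f_I(y)\le Ce^{-|y|^2/4},\qquad|\nabla\log f_I(y)+y|\le C\delta_I(1+|y|^2)\qquad(|y|\le3\rho).\tag{9}$$
The constant $C$ here is unaffected by decreasing $c_1$. Integrating $f_I-F_I$ over a ball also shows that, for each fixed $\eta\in(0,1]$,
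$$\mathbb P(|y_I|>\eta\rho)\le Ce^{-c(\eta)m}.\tag{10}$$

**Step 2: one split.** Let $I$ have halves $I',I''$. The $d\times2d$ matrix $\Sigma_I^{-1/2}[\Sigma_{I'}^{1/2},\Sigma_{I''}^{1/2}]$ has orthonormal rows. Complete it to an orthogonal matrix $O_I$, and define $x_I$ by
$$(y_I,x_I)=O_I(y_{I'},y_{I''}).$$
By (9) and independence, on the ball of radius $3\rho$ the density of $(y_I,x_I)$ is $\exp(-\frac12|s|^2-\frac12|x|^2+P(s,x))$, where $|\nabla P|\le C\delta_I(1+|s|^2+|x|^2)$.

For $|s|\le\rho$ put $a=1+|s|$ and $P_s(x)=\chi(x/\rho)(P(s,x)-P(s,0))$. Then
$$|\nabla P_s(x)|\le C\delta_I(a^2+|x|^2)\mathbf 1_{|x|\le2\rho}.$$
Since $\delta_I\rho\le c_1$, this is at most $(a+|x|)/2$ once $c_1$ is small enough. Lemma 7 gives a map $T_s$ sending the probability measure $\mu_s\propto e^{P_s}\mathcal N$ to $\mathcal N$. Its construction is measurable in $s$.

Because $|x|\le C(a+|T_s(x)|)$, we can fix $\eta\in(0,1]$ such that $\mu_s(|x|>\rho)\le Ce^{-cm}$ whenever $|s|\le\eta\rho$. Put $g_I=T_{y_I}(x_I)$ if $|y_I|\le\eta\rho$, and $g_I=0$ otherwise.

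On $|x|\le\rho$, the conditional law of $x_I$ given $y_I=s$ is proportional to $\mu_s$. Their total variation distance is therefore at most the sum of their masses outside that ball. By (10) and $|x_I|\le|y_{I'}|+|y_{I''}|$, we have $\mathbb P(|x_I|>\rho)\le Ce^{-cm}$. Hence
$$d_{TV}\big(\operatorname{law}(y_I,g_I),\ \operatorname{law}(y_I)\otimes\mathcal N\big)\le Ce^{-cm}.\tag{11}$$

Let $\mathcal E$ be the event that $|y_I|\le\eta\rho$ for all dyadic $I$. Then $\mathbb P(\mathcal E^c)\le Ce^{-cm}$, and on $\mathcal E$,
$$|x_I-g_I|\le C\delta_I(1+|y_{I'}|^2+|y_{I''}|^2).\tag{12}$$
The same argument without the parameter $s$ gives a function $g_*$ of $y_{I_*}$ whose law is within $Ce^{-cm}$ of $\mathcal N$, and such that $|y_{I_*}-g_*|\le C\delta_{I_*}(1+|y_{I_*}|^2)$ on $\mathcal E$.

**Step 3: the Gaussian vectors.** Let $d_I$ be the total variation distance between the law of $(y_I,(g_J)_{J\subset I,\,|J|\ge2})$ and the product of $\operatorname{law}(y_I)$ with copies of $\mathcal N$. The two halves of $I$ are independent, and $(y_I,g_I)$ is a function of $(y_{I'},y_{I''})$. So (11) gives
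$$d_I\le d_{I'}+d_{I''}+Ce^{-cm}.$$
Consequently $(g_*,(g_I))$ can be coupled to agree with an i.i.d. standard Gaussian family $(\tilde g_*,(\tilde g_I))$ outside probability $Cne^{-cm}$.

The map $(y_{\{j\}})_j\mapsto(y_{I_*},(x_I)_I)$ is orthogonal. Apply its inverse to $(\tilde g_*,(\tilde g_I))$ and multiply the $j$-th output by $\Sigma_j^{1/2}$. This defines independent vectors $G_j\sim N(0,\Sigma_j)$.

**Step 4: the error.** Fix $i$. There are deterministic matrices $A_*,A_I$ such that
$$\sum_{j\le i}(Z_j-G_j)=A_*(y_{I_*}-\tilde g_*)+\sum_IA_I(x_I-\tilde g_I).$$
Here $A_I=\operatorname{Cov}(\sum_{j\le i}G_j,\tilde g_I)$, and similarly for $A_*$. The vector $\tilde g_I$ is a linear function of $(G_j)_{j\in I}$ and is uncorrelated with their sum. So $A_I=0$ unless $i\in I$. By Cauchy–Schwarz, $\|A_I\|\le C/\delta_I$ and $\|A_*\|\le C/\delta_{I_*}$.

Let $\{i\}=I_0\subset I_1\subset\dots\subset I_M$ be the dyadic intervals containing $i$. Put $D_0=I_0$ and $D_l=I_l\setminus I_{l-1}$. Then $|y_{I_k}|\le C\sum_{l\le k}2^{-(k-l)/2}|y_{D_l}|$, and so $\sum_k|y_{I_k}|^2\le C\sum_l|y_{D_l}|^2$. On $\mathcal E\cap\{g=\tilde g\}$, (12) therefore gives
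$$\Big|\sum_{j\le i}(Z_j-G_j)\Big|\le C\Big(M+1+\sum_{l=0}^M|y_{D_l}|^2\Big).$$

The $y_{D_l}$ are independent, and $\mathbb E[e^{|y_{D_l}|^2/8};\,|y_{D_l}|\le\eta\rho]\le C$ by (9). Hence
$$\mathbb P\Big(\mathcal E,\ \sum_l|y_{D_l}|^2>m\Big)\le C^{M+1}e^{-m/8}\le n^Ce^{-m/8}.$$
A union bound over $i$ completes the proof. ∎

## 6. Almost sure approximation

**Proof of Theorem 3(i).** Let $n_j=2^{2^j}$ and $m_j=\lceil K\log n_j\rceil$. For all large $j$, apply Proposition 9 to the window $(n_{j-1},n_j]$ with $m=m_j$. In the forward case take $\Theta=(X_k)_{k\le n_{j-1}}$. In the backward case reverse the window and take $\Theta=(X_k)_{k>n_j}$.

Represent the Gaussian family of window $j$ as a function of $\Theta$, of the $X_k$ in the window, and of a fresh uniform variable. This family is independent of $\Theta$ and the other uniform variables, taken jointly. In the forward case those variables determine all earlier Gaussian families, and in the backward case all later ones. In both cases the families are therefore mutually independent.

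In a reversed window, a forward partial sum is the total minus a reversed partial sum. So in either case the Gaussian families concatenate to a process $G(n)$ with independent increments. By Borel–Cantelli, almost surely, for $n$ in window $j$,
$$|S_n-G(n)|=O(m_1+\dots+m_j)=O(2^j)=O(\log n).$$
By (4), window $l$ contributes $O(m_l)$ to $\operatorname{Cov}G(n)-V_n$, so this difference is also $O(\log n)$. ∎

**Proof of Theorem 2.** Here the $X_k$ need not be centred. We use analytic perturbation of the simple isolated eigenvalue $1$ of $Q(0)$. For small $z$ and large $k$, with indices in the order of the filtration, it gives
$$\log\mathbb Ee^{z\cdot S_{a,a+k}}=kp(z)+q_a(z)+O(\vartheta^k),\tag{13}$$
where $\vartheta<1$, and $p,q_a$ are holomorphic and uniformly bounded. Put $\mu=\nabla p(0)$ and $\Sigma=\nabla^2p(0)$. Then
$$\mathbb ES_k=k\mu+O(1),\qquad\operatorname{Cov}S_{a,a+k}=k\Sigma+\nabla^2q_a(0)+O(\vartheta^k).$$

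Suppose first that $\Sigma$ is nonsingular. Then (N) holds, and we run the previous proof for the centred variables. In each window $\Sigma_l=m\Sigma+O(\vartheta^{(l-1)m})$, so $\sum_l\|\Sigma_l^{1/2}-(m\Sigma)^{1/2}\|\le C$.

Replace $G_l$ by $(m\Sigma)^{1/2}\Sigma_l^{-1/2}G_l$. This changes the partial sums in the window by at most $C\max_l|\Sigma_l^{-1/2}G_l|$, which is at most $Cm$ outside probability $Ce^{-cm}$. Using independent randomness, make the new vectors the block increments of a Brownian motion $W$ with covariance $\Sigma$. By (1), $S_n=n\mu+W(n)+O(\log n)$ a.s.

In general, this argument handles the projection of $S_n$ onto the range of $\Sigma$. Let $v\in\ker\Sigma$. Then $v\cdot(S_k-k\mu)$ is bounded in $L^2$. Its characteristic function therefore stays within $1/2$ of $1$ on a fixed interval around $0$, and has a bounded logarithm there. By (13), $p(itv)=itv\cdot\mu$ for small real $t$, and hence $p(zv)=zv\cdot\mu$ for small complex $z$.

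Now (13) gives $\sup_k\mathbb Ee^{c|v\cdot(S_k-k\mu)|}<\infty$. By Borel–Cantelli, $v\cdot(S_k-k\mu)=O(\log k)$ a.s. ∎

## 7. The variance clock: proof of Theorem 3(ii)

Following [CCH], we extract a quasi-uniform grid. Fix $D>\sup_k|V_k-V_{k-1}|$ and put
$$t_j=\min\{k\ge0:V_k\ge jD\}.$$
The $t_j$ increase strictly, and $jD\le V_{t_j}<(j+1)D$. By (4), $V_k\ge V_{t_j}-C$ for $k\ge t_j$. So $V_k=jD+O(1)$ on $[t_j,t_{j+1}]$, and every sum inside one grid cell has variance at most $C$.

The cells may be arbitrarily long. We show that their operators are nevertheless uniformly bounded. Let $(a,b]$ be a cell, indexed in the order of the filtration. Consider the martingale of [CCH],
$$M_k=\mathbb E[S_{a,b}\mid\mathcal F_k]=S_{a,k}+u_k,\qquad u_k=\sum_{k<i\le b}\mathbb E[X_i\mid\mathcal F_k].$$
Differentiate the first identity of Lemma 4(a) at $0$, using that $J_k$ maps boundedly into $L^\infty$. This gives
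$$\|u_k\|_\infty\le C,\qquad\big\|\mathbb E[S_{k,b}^2\mid\mathcal F_k]\big\|_\infty\le|\Lambda_{k,b}''(0)|+C\le C.$$
So $M$ has bounded increments and $\mathbb E[(M_b-M_{k-1})^2\mid\mathcal F_k]\le C$ for $a<k\le b$.

Under this last condition, the John–Nirenberg inequality for martingales [Ga] states that $\mathbb E\exp(c\max_k|M_k-M_a|)\le C$. Hence
$$\mathbb E\exp\big(c\max_{a\le k\le b}|S_{a,k}|\big)\le C.\tag{14}$$
By Lemma 4(a), $|e^{\Lambda_{a,b}(z)}|\le C$ for $|z|\le c$. By Lemma 4(b), $\|Q_{a,b}(z)\|\le C$ on the same disc.

Thus the cell sums $S_{t_{j-1},t_j}$ satisfy (S), with the products over cells as operators. They satisfy (N) by (4). Apply Theorem 3(i) and embed its Gaussian process in a standard Brownian motion $B$. We get
$$S_{t_j}=B(v_j)+O(\log j)\quad\text{a.s.},\qquad v_j=jD+O(\log j).$$
For $t_j\le n<t_{j+1}$, (14) and Borel–Cantelli give $S_n-S_{t_j}=O(\log j)$. Also $B(V_n)-B(v_j)=O(\log j)$ by (1). Since $V_n=jD+O(1)$, the theorem follows. ∎

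## 8. Applications

### Time changes

The next lemma shows that the KMT property survives inducing and suspension. For i.i.d. cycles see [MR, BS].

**Lemma 10.** *Let $(\Phi_k,\tau_k)_{k\geq1}$ be an integrable stationary ergodic sequence in $\mathbb R^d\times(0,\infty)$ whose partial sums $(\Phi^{(n)},\tau^{(n)})$ have the KMT property. Put $n(t)=\max\{n:\tau^{(n)}\le t\}$. Under every probability measure absolutely continuous with respect to $\mathbb P$, the process $\Phi^{(n(t))}$ has the KMT property, and $\tau_{n(t)+1}=O(\log t)$ a.s.*

*Proof.* By ergodicity, the old and new laws of the sequence agree on shift-invariant events. The shift-coupling theorem [AT] states that two such sequences can be coupled to coincide after almost surely finite random shifts. By (1), the KMT property of the partial sums therefore holds under the new law too.

Put $\bar\tau=\mathbb E\tau_1$. We have $n(t)\sim t/\bar\tau$, and $\tau_n=O(\log n)$ by (1). This proves the last assertion and gives $\tau^{(n(t))}=t+O(\log t)$. Subtracting $\tau_k\mathbb E\Phi_1/\bar\tau$ from $\Phi_k$, we may assume $\mathbb E\Phi_1=0$. Then
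$$(\Phi^{(n)},\tau^{(n)})=(W(n),R(n))+O(\log n),\qquad R(s)=\bar\tau s+W'(s),$$
where $(W,W')$ is a Brownian motion in $\mathbb R^{d+1}$.

Let $\sigma_j$ be the first time $R$ reaches the integer $j$. By the strong Markov property, $(W(\sigma_j))_j$ has i.i.d. increments. The time $\sigma_1$ has an exponential moment, so by Cauchy–Schwarz and the exponential martingale $W(\sigma_1)$ has one too. Theorem 2, with $\mathcal B=\mathbb C$, gives the KMT property for $W(\sigma_j)$.

Let $j=\lfloor t\rfloor$ and $\Delta=|n(t)-\sigma_j|$. Both $n(t)$ and $\sigma_j$ are $O(t)$, and $R(n(t))-R(\sigma_j)=O(\log t)$. By (1),
$$\bar\tau\Delta=O\big(\log t+\sqrt{(1+\Delta)\log t}\big),$$
so $\Delta=O(\log t)$. A second use of (1) gives $\Phi^{(n(t))}=W(\sigma_j)+O(\log t)$, which proves the lemma. ∎

### Proof of Theorem 1

Let $F$ be a probability-preserving map with transfer operator $\mathcal L$, and let $X_k=v\circ F^{k-1}$. The backward case of (S2) holds with
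$$\mathcal F_k=\sigma(F^{n-k}),\qquad J_kg=g\circ F^{n-k},\qquad Q(z)g=\mathcal L(e^{z\cdot v}g).$$
So Theorem 2 applies whenever $\mathcal L^k$ converges exponentially fast to the integral on a Banach space of integrable functions, containing the constants, on which $Q(z)$ is holomorphic near $0$.

**(a)** In the setting of [CDKM, §2.1], $f$ acts on a bounded metric space. There are a subset $Y$, a countable partition $\{a\}$ of $Y$, and a return time $\tau$ that is constant on each $a$ and has exponential tails. The map $F=f^\tau$ sends each $a$ bijectively onto $Y$, with uniform expansion and uniformly Hölder distortion. Moreover $d(f^\ell y,f^\ell y')\le C\,d(Fy,Fy')$ for $y,y'\in a$ and $\ell\le\tau(a)$.

Let $\mu_Y$ be the absolutely continuous invariant probability of $F$, and let $s$ be the separation time. For $\beta<1$ close to $1$, let $\mathcal B$ be the Banach algebra of bounded functions that are Lipschitz for $\beta^{s}$. Gibbs–Markov theory [AD] gives exponential convergence of $\mathcal L^k$ on $\mathcal B$, and
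$$\mathcal Lg=\sum_a\zeta_a\,g\circ y_a,\qquad\|\zeta_a\|_{\mathcal B}\le C\mu_Y(a),$$
where the $y_a$ are the inverse branches.

Given a Hölder observable $\varphi$, put $\Phi=\sum_{\ell<\tau}\varphi\circ f^\ell$ and $v=(\Phi,\tau)$. Then $\|v\circ y_a\|_{\mathcal B}\le C\tau(a)$. The $a$-th term of $Q(z)$ thus has norm at most $C\mu_Y(a)e^{C|z|\tau(a)}$, which is summable for small $|z|$. By Theorem 2, the Birkhoff sums of $v$ under $F$ have the KMT property.

The physical measure of $f$ is the law of $f^\ell y$, where $y$ has law $\tau\,d\mu_Y/\bar\tau$ and $\ell$ is uniform on $\{0,\dots,\tau(y)-1\}$. In the notation of Lemma 10,
$$\Big|\sum_{k<t}\varphi(f^ky)-\Phi^{(n(t))}\Big|\le\|\varphi\|_\infty\tau_{n(t)+1}.$$
Lemma 10 gives the result for the orbit of $y$. By (1), the shift by $\ell$ is harmless.

**(b)** We use Sinai's reduction as proved in [MN1, §3]. The lift of a Hölder observable to the hyperbolic tower is a bounded coboundary plus a bounded function on the quotient tower that is Lipschitz for $\beta^s$, for some $\beta<1$. The quotient tower has a full-branch Gibbs–Markov base, and the induced observable again satisfies $\|v\circ y_a\|_{\mathcal B}\le C\tau(a)$. So the proof of (a) applies.

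The collision map of the finite-horizon Lorentz gas has such a tower [Y]. The same reduction applies to the displacement and the free flight time [MN1, MN2]. Lemma 10, applied to this pair, gives the result in continuous time.

**(c)** By [Bo], the diffeomorphism case reduces, up to a bounded coboundary, to a Hölder observable on a mixing one-sided subshift of finite type with a Gibbs measure. There $\mathcal L^k$ converges exponentially on the Hölder algebra, so Theorem 2 applies.

By [BR], the flow is modelled by a suspension with Hölder roof $\tau$ over a mixing two-sided subshift with a Gibbs measure. Apply Lemma 10, with $\Phi$ the integral of the observable along a fibre.

**(d)** Let $x_k$ be the direction of $A_k\cdots A_1x$. Put $J_kg=g(x_k)$ and
$$Q(z)g(x)=\mathbb E\big[(\|A_1x\|/\|x\|)^zg(A_1x)\big].$$
Le Page's theorem [BL, Ch. V] states that, on Hölder functions of small exponent on projective space, $Q(z)$ is holomorphic near $0$ and $Q(0)^k$ converges exponentially to a rank-one projection. The forward case of Theorem 2 applies. ∎

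### Inhomogeneous systems

**Corollary 11.** *In each of the following settings, $V_n\to\infty$ implies $S_n-\mathbb ES_n=B(V_n)+O(\log V_n)$ a.s., for a suitable coupling.*

(a) *$X_k=f_k(\xi_{k-1},\xi_k)$, where the $f_k$ are real and uniformly bounded, and $\xi$ is a Markov chain whose transition kernels satisfy, for some $n_0$,*
$$\sup_{k,x,x'}d_{TV}\big(P_{k,k+n_0}(x,\cdot),P_{k,k+n_0}(x',\cdot)\big)<1.$$

(b) *$S_n=\sum_{j<n}f_j\circ T_0^j$ under the reference measure $m_0$, where $T_0^j=T_{j-1}\circ\dots\circ T_0$ is a sequential expanding system as in [DH, §2] and $\sup_j\|f_j\|_{BV}<\infty$.*

*Proof.* (a) Take for $\mathcal B_k$ the bounded measurable functions, with $J_kg=g(\xi_k)$ and
$$Q_k(z)g(x)=\int e^{zf_k(x,y)}g(y)P_{k-1,k}(x,dy).$$
The hypothesis makes oscillations contract exponentially, which gives (S3). Theorem 3(ii) applies.

(b) The $BV$ spaces of [DH] are algebras that embed in $L^\infty$, uniformly in $j$. The sequential Ruelle–Perron–Frobenius theorem of [DH, §2] states that the transfer operators satisfy
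$$\|\mathcal L_{j+n-1}\cdots\mathcal L_jg-m_j(g)h_{j+n}\|_{BV}\le C\theta^n\|g\|_{BV},$$
where the $h_j$ are bounded in $BV$ and uniformly bounded below by a positive constant. So the densities $\rho_j=\mathcal L_{j-1}\cdots\mathcal L_0\mathbf 1$ have the same two properties for $j\ge j_0$.

Discard the first $j_0$ summands. This changes $S_n$ by $O(1)$, and also $V_n$ by $O(1)$, because the displayed estimate makes covariances decay exponentially. At time $j$, take the vector $\rho_j$, the map $g\mapsto(g/\rho_j)\circ T_0^j$, and the operator $g\mapsto\mathcal L_j(e^{zf_j}g)$. These satisfy the backward case of (S), and Theorem 3(ii) applies. ∎

### Optimality

The following is the classical Erdős–Rényi argument. Suppose $d=1$, $|X_k-\mu|\le A$, and $W$ has variance $\sigma^2>0$. Split $[0,n]$ into intervals of length $k=\lfloor\varepsilon\log n\rfloor$. Each increment of $W$ exceeds $\sigma\sqrt{k\log n}$ with probability $n^{-1/2+o(1)}$, independently of the others. So almost surely at least one does, for all large $n$.

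The corresponding increment of $S_j-j\mu$ is at most $Ak$. Choose $\varepsilon$ with $\sigma\sqrt\varepsilon>A\varepsilon$. Then, for every coupling,
$$\limsup_{n\to\infty}\frac{|S_n-n\mu-W(n)|}{\log n}>0\quad\text{a.s.}$$

## References

[AD] J. Aaronson, M. Denker, *Local limit theorems for partial sums of stationary sequences generated by Gibbs–Markov maps*, Stoch. Dyn. 1 (2001).

[AT] D. Aldous, H. Thorisson, *Shift-coupling*, Stochastic Process. Appl. 44 (1993).

[BL] P. Bougerol, J. Lacroix, *Products of Random Matrices with Applications to Schrödinger Operators*, Birkhäuser, 1985.

[BLW] I. Berkes, W. Liu, W. B. Wu, *Komlós–Major–Tusnády approximation under dependence*, Ann. Probab. 42 (2014).

[Bo] R. Bowen, *Equilibrium States and the Ergodic Theory of Anosov Diffeomorphisms*, Lecture Notes in Math. 470, 1975.

[BR] R. Bowen, D. Ruelle, *The ergodic theory of Axiom A flows*, Invent. Math. 29 (1975).

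[BS] E. Bashtova, A. Shashkin, *Strong Gaussian approximation for cumulative processes*, arXiv:2006.09583.

[CCH] C. Chen, X. Chen, J. Hong, *The law of iterated logarithm for numerical approximation of time-homogeneous Markov process*, arXiv preprint, November 2025.

[CDKM] C. Cuny, J. Dedecker, A. Korepanov, F. Merlevède, *Rates in almost sure invariance principle for quickly mixing dynamical systems*, arXiv:1811.09094.

[CDM] C. Cuny, J. Dedecker, F. Merlevède, *Strong approximations for a class of dependent random variables with semi-exponential tails*, J. Theoret. Probab. 37 (2024).

[DH] D. Dolgopyat, Y. Hafouta, *Rates of convergence in CLT and ASIP for sequences of expanding maps*, arXiv:2401.08802.

[Ga] A. Garsia, *Martingale Inequalities*, Benjamin, 1973.

[Go] S. Gouëzel, *Almost sure invariance principle for dynamical systems by spectral methods*, Ann. Probab. 38 (2010).

[GZ] F. Götze, A. Zaitsev, *Multidimensional Hungarian construction for vectors with almost Gaussian smooth distributions*, in Asymptotic Methods in Probability and Statistics with Applications, Birkhäuser, 2001.

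[H] Y. Hafouta, *An almost sure invariance principle for some classes of non-stationary mixing sequences*, arXiv:2005.02915.

[KM] Y.-H. Kim, E. Milman, *A generalization of Caffarelli's contraction theorem via (reverse) heat flow*, Math. Ann. 354 (2012).

[KMT] J. Komlós, P. Major, G. Tusnády, *An approximation of partial sums of independent RV's, and the sample DF*, I and II, Z. Wahrsch. Verw. Gebiete 32 (1975) and 34 (1976).

[Ko] A. Korepanov, *Rates in almost sure invariance principle for dynamical systems with some hyperbolicity*, Comm. Math. Phys. 363 (2018).

[MN1] I. Melbourne, M. Nicol, *Almost sure invariance principle for nonuniformly hyperbolic systems*, Comm. Math. Phys. 260 (2005).

[MN2] I. Melbourne, M. Nicol, *A vector-valued almost sure invariance principle for hyperbolic dynamical systems*, Ann. Probab. 37 (2009).

[MR] F. Merlevède, E. Rio, *Strong approximation for additive functionals of geometrically ergodic Markov chains*, Electron. J. Probab. 20 (2015).

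[RMP] *Limit theorems for random matrix products with a simple top Lyapunov exponent*, arXiv:2610.12678.

[Y] L.-S. Young, *Statistical properties of dynamical systems with some hyperbolicity*, Ann. of Math. 147 (1998).

[Z] A. Zaitsev, *Multidimensional version of the results of Komlós, Major and Tusnády for vectors with finite exponential moments*, ESAIM Probab. Statist. 2 (1998).
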